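\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the mesoscopic fluctuations of the eigenvalues of sums of random permutation matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the sum of $d\ge2$ independent uniform permutation matrices and of their transposes, as well as uniform random regular graphs of any fixed degree $D\ge 3$. In the bulk of the spectrum, smooth linear statistics satisfy the central limit theorem of the Gaussian Orthogonal Ensemble on every mesoscopic scale: the width $\delta_n$ of the window only has to satisfy $\delta_n\to0$ and $n\delta_n\to\infty$. The eigenvalue counting function is asymptotically Gaussian and logarithmically correlated, and each bulk eigenvalue has Gaussian fluctuations of order $\sqrt{\log n}/n$. Thus two permutations are enough to replace the Poissonian behavior of a single permutation matrix by Wigner--Dyson behavior.
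\end{abstract}

\subsection*{Notation}
Both $U\ll V$ and $U=\cO(V)$ mean $|U|\le CV$. Constants may depend on the degree, on the interval $I$ introduced below, and on data declared to be fixed, but not on $n$ or on the spectral parameter. For a matrix $M$, we write $\|M\|$ for its operator norm and $M_{FW}$ for its submatrix with rows in $F$ and columns in $W$. The coordinate projection on $F$ is $\Pi_F$.

\section{Introduction}

The eigenvalues of a permutation matrix are determined by its cycle lengths, and this makes their fluctuations accessible. Wieand \cite{Wie} showed that the number of eigenvalues in a fixed arc is asymptotically Gaussian, with a variance of order $\log n$, and Bahier \cite{Bah} treated mesoscopic arcs for a modified ensemble. The Gaussian ensembles show the same logarithmic growth (Costin and Lebowitz \cite{CL}), and their individual eigenvalues have Gaussian fluctuations (Gustavsson \cite{Gus}, O'Rourke \cite{OR}).

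Smooth statistics distinguish the two kinds of matrices. For the classical compact groups \cite{Sos}, the GOE \cite{BK} and Wigner matrices \cite{HK}, mesoscopic linear statistics converge without normalization to a Gaussian law, whose variance is a multiple of the squared $H^{1/2}$ seminorm of the test function. For a permutation matrix, Ben Arous and Dang \cite{BD} found non-Gaussian macroscopic limits. Bahier and Najnudel \cite{BN} then dealt with all mesoscopic scales around the point $1$: either the variance diverges logarithmically, or the limit is a functional of a Poisson process.

Adding a fixed number of permutation matrices to their transposes gives a random regular graph, whose spectrum is no longer explicit. Its macroscopic linear statistics, for analytic test functions, still have non-Gaussian limits built from Poisson variables (Dumitriu, Johnson, Pal and Paquette \cite{DJPP}, Johnson \cite{Joh}). At the microscopic scale, GOE statistics were conjectured in \cite{JMRR} and proven for polynomially growing degree in \cite{BHKY}. For fixed degree, local laws are due to Bauerschmidt, Huang and Yau \cite{BHY} and to Huang and Yau \cite{HY}. Huang, McKenzie and Yau \cite{HMY} obtained rigidity up to a factor $n^{o(1)}$, and edge universality. A recent preprint \cite{OAI} proves that the microscopic point process in the bulk converges to that of the GOE.

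These results leave open the scales in between. Rigidity bounds the fluctuations without giving their law, and microscopic convergence only reaches windows in which the number of eigenvalues diverges at an unspecified slow rate. To our knowledge, for fixed degree, no central limit theorem was available in the bulk at a scale $n^{-\alpha}$ with $0<\alpha<1$, or for a single bulk eigenvalue. We prove such theorems in the whole mesoscopic range.

Fix $D\ge3$ and put $q=D-1$. Let $A$ be one of the following $n\times n$ matrices.
\begin{itemize}
\item \emph{Permutation model.} Here $D=2d$ and $A=\sum_{t=1}^d(M^{\sigma_t}+(M^{\sigma_t})^T)$, where $M^{\sigma_1},\dots,M^{\sigma_d}$ are independent uniform permutation matrices.
\item \emph{Configuration model.} Here $nD$ is even and $A$ is the adjacency matrix of the multigraph given by a uniform matching of $nD$ half-edges, $D$ at each vertex. A loop counts twice.
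\item \emph{Uniform model.} Here $nD$ is even and $A$ is the adjacency matrix of a uniform simple $D$-regular graph.
\end{itemize}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $A$. Their limiting density is the Kesten--McKay density \cite{McK}
\[
\rho(x)=\frac{D\sqrt{4q-x^2}}{2\pi(D^2-x^2)},\qquad |x|\le2\sqrt q .
\]
We set
\[
N_n(E)=\#\{k:\lambda_k\le E\}-n\int_{-\infty}^E\rho(x)\,dx,\qquad \hat f(\lambda)=\int f(x)e^{-2i\pi x\lambda}dx .
\]

\begin{theorem}\label{main}
Fix a compact interval $I\subset(-2\sqrt q,2\sqrt q)$. In each of the three models, the following holds as $n\to\infty$. The energies $E,E_1,\dots,E_k\in I$ may depend on $n$.
\begin{enumerate}
\item[(i)] If $\delta_n\to0$, $n\delta_n\to\infty$, and $f$ is a real $\mathcal C^2$ function with compact support, then
\[
\sum_{j=1}^n f\Big(\frac{\lambda_j-E}{\delta_n}\Big)-n\int f\Big(\frac{x-E}{\delta_n}\Big)\rho(x)\,dx
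\overset{d}{\longrightarrow}\mathcal N\Big(0,\,2\int_{\mathbb R}|\lambda|\,|\hat f(\lambda)|^2d\lambda\Big).
\]
\item[(ii)] Fix real numbers $\alpha_1,\dots,\alpha_k$ and suppose that
\[
V_n:=\frac1{\pi^2}\sum_{j,l}\alpha_j\alpha_l\log\frac1{|E_j-E_l|+1/n}\longrightarrow\infty .
\]
Then $V_n^{-1/2}\sum_j\alpha_jN_n(E_j)\overset{d}{\longrightarrow}\mathcal N(0,1)$.
\item[(iii)] If $j=j(n)$ and the point $x_j$ defined by $\int_{-\infty}^{x_j}\rho=j/n$ lies in $I$, then
\[
\frac{\pi n\rho(x_j)}{\sqrt{\log n}}\,(\lambda_j-x_j)\overset{d}{\longrightarrow}\mathcal N(0,1).
\]
\end{enumerate}
\end{theorem}

The proof is self-contained. We cut a few random edges and attach infinite trees to the free ends. The non-backtracking Green function between these ends is bounded deterministically, and its entries have typical size $(n\eta)^{-1/2}$ at distance $\eta$ from the real axis. The main work is to show that their second moment does not come from rare large entries, which is where $q\ge2$ is needed. One switching then gives a loop equation whose error is integrable over all scales.

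Several ideas come from earlier work. Tree extensions and local resampling come from \cite{BHY,HY}, and loop equations based on switchings appear in \cite{HMY}. Contraction arguments for recursions on trees are in the spirit of \cite{FHS}, and exchangeable pairs are used as in \cite{Cha,Joh}. Proposition~\ref{local} is a local law, proven here in the form that we need; local laws for these graphs are not new.

\section{Expression of the statistics in terms of the matrices $R^F$}

Let $H=\{1,\dots,n\}\times\{1,\dots,D\}$ be the set of half-edges, $v(a)$ the vertex of $a\in H$, and $Q$ the matrix $Q_{xa}=\one_{v(a)=x}$. We divide $H$ into \emph{types} $H_t$, with an involution $t\mapsto\bar t$. In the permutation model, $H_t=\{1,\dots,n\}\times\{t\}$ and $\bar t=t\pm d$. In the configuration model there is a single type. In both cases
\[
A=QJQ^T,
\]
where $J$ is uniform among the fixed-point-free involutions of $H$ which send each $H_t$ to $H_{\bar t}$. We write $a'=Ja$ and call $e(a)=\{a,a'\}$ an edge.

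The uniform model is the configuration model conditioned on the event $\cS$ that the graph is simple, and $\P(\cS)\gg1$ for large $n$ \cite{Bol}. For the other two models, $\cS$ denotes the sure event. We always compute with the unconditioned matching.

Let $z$ have real part in $I$, and put $\eta=|\Im z|>0$ and $\bar\eta=\min(\eta,1)$. Our estimates hold for every $I$, so we may also use them on discs of radius $c\bar\eta$ around $z$, for a small $c>0$. We take $\Im z>0$ in the proofs, the other case following by conjugation.

Let $m=m(z)$ be the root of $qm^2+zm+1=0$ with $|m|<q^{-1/2}$. Then $\Im m>0$, $\partial_zm=m^2/(1-qm^2)$, and $m/(1-m^2)=\int\rho(x)(x-z)^{-1}dx$. Moreover
\[
|m|\le1/\eta,\qquad \eta+\Im m\gg1,\qquad |1-qm^2|\gg1 .
\]
For bounded $\eta$ we also have $\Im m\gg1$ and $1-q|m|^2\ll\eta$. We study
\[
L(z)=\sum_j\log(\lambda_j-z)-n\int\log(x-z)\rho(x)\,dx,\qquad
Y(z)=-L'(z),
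\]
with the principal branch of the logarithm. Thus $Y=\tr(A-z)^{-1}-nm/(1-m^2)$.

For a union $F$ of edges, let $J_F=J\Pi_{H\setminus F}$, $S=m(Q^TQ-1)$, and
\[
A^F=Q(J_F-m\Pi_F)Q^T,\qquad G^F=(A^F-z)^{-1},\qquad R^F=(S^{-1}+J_F)^{-1}.
\]
These symmetric matrices do not depend on how $F$ is matched. We say that $F$ is \emph{cut}. We omit $F$ when it is empty, and abbreviate $G^F_{v(a)v(b)}$ as $G^F_{ab}$. Since $\Im(z-A^F)=\eta+\Im m\,Q\Pi_FQ^T$, we have $\|G^F\|\le1/\eta$ and, for each vertex $x$,
\begin{equation}\label{ward}
\eta\sum_y|G^F_{xy}|^2+\Im m\sum_{b\in F}|G^F_{xb}|^2=\Im G^F_{xx}.
\end{equation}

\begin{lemma}
The matrix $R^F$ exists. With $K=(1-mJ_F)^{-1}$,
\begin{equation}\label{RG}
R^F=(1-m^2)KQ^TG^FQK-mK .
\end{equation}
Moreover,
\begin{equation}\label{YR}
Y=-\frac{m}{1-qm^2}\sum_{a\in H}R_{aa'} .
\end{equation}
\end{lemma}

\begin{proof}
From $QQ^T=D$ we get $S^{-1}=m^{-1}(Q^TQ/q-1)$, so that
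\[
S^{-1}+J_F=-m^{-1}(K^{-1}-Q^TQ/q).
\]
Also $(1-m^2)K=1+m(J_F-m\Pi_F)$, whence $q-QKQ^T=-m(A^F-z)/(1-m^2)$. Woodbury's formula gives \eqref{RG}. Taking determinants with $F=\emptyset$ gives the Ihara--Bass formula \cite{Bass}
\[
\det(1+JS)=m^n(1-m^2)^{n(q-1)/2}\det(A-z).
\]
Its logarithmic derivative is \eqref{YR}.
\end{proof}

If $F$ is the disjoint union of two unions of edges $F_0$ and $F_1$, the resolvent identity gives
\begin{equation}\label{res}
\begin{gathered}
R^F-R^{F_0}=R^FJ\Pi_{F_1}R^{F_0}=R^{F_0}J\Pi_{F_1}R^F,\\
R^{F_0}_{FF}=R^F_{FF}\,(1+J\Pi_{F_1}R^F_{FF})^{-1}.
\end{gathered}
\end{equation}
If a matching $\tilde J$ agrees with $J$ outside $F$, then
\begin{equation}\label{det}
\frac{\det(\tilde A-z)}{\det(A-z)}=\frac{\det(1+\tilde JR^F_{FF})}{\det(1+JR^F_{FF})}.
\end{equation}
A tilde on a function of the matching means that it is evaluated at $\tilde J$. All cut sets below have bounded size.

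\begin{lemma}\label{bounds}
The following bounds hold for every matching.
\begin{enumerate}
\item[(i)] $\|R^F_{FF}\|\ll(1+\eta)^{-1}$ and $\|\partial_zR^F_{FF}\|+\|R^F\|\ll1/\bar\eta$.
\item[(ii)] For $a\in F$, $\sum_b|R^F_{ab}|^2\ll1/\bar\eta$ and $\sum_{b\in H_t}R^F_{ab}\ll1$. Also $\sum_{b\in H_t}R_{ab}\ll1$ for every $a$.
\item[(iii)] In the setting of \eqref{res}, $\|R^F_{xF_1}\|\ll\|R^{F_0}_{xF_1}\|$ for all $x\in H$.
\item[(iv)] Let $J$ and $\tilde J$ differ on $\cO(1)$ half-edges, with cut sets $F$ and $\tilde F$. Then, summing over their common edges,
\[
\sum_e\|R^{F\cup e}_{ee}-\tilde R^{\tilde F\cup e}_{ee}\|\ll1/\bar\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ward}, $|G^F_{ab}|\le(\eta+\Im m)^{-1}$ for $a,b\in F$. As $K$ is the identity on $F$, formula \eqref{RG}, Cauchy's estimate and \eqref{ward} give (i) and the first part of (ii).

For $F=\emptyset$, the vector $QK\one_{H_t}$ is constant and $G\one=\one/(D-z)$. Hence $R\one_{H_t}$ has bounded entries. The identity $R^F=R+R^FJ\Pi_FR$ completes (ii). Item (iii) follows from $R^F_{xF_1}=R^{F_0}_{xF_1}(1+JR^F_{F_1F_1})$.

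For (iv), we may discard the edges in $F\cup\tilde F$. For the others, \eqref{res} gives
\[
R^{F\cup e}_{ee}-\tilde R^{\tilde F\cup e}_{ee}=(1+R^{F\cup e}_{ee}J)\,(R^F-\tilde R^{\tilde F})_{ee}\,(1+J\tilde R^{\tilde F\cup e}_{ee}).
\]
The outer factors are bounded. The sum of the norms of the diagonal blocks of $R^F-\tilde R^{\tilde F}$ is at most its trace norm. This matrix has rank $\cO(1)$ and norm $\cO(1/\bar\eta)$.
\end{proof}

We next compute the effect of removing a vertex. Let $a\in F$. Assume that there is no loop at $v=v(a)$ and that the other half-edges $c_1,\dots,c_q$ at $v$ are not in $F$. Put $y_j=Jc_j$ and $F^+=F\cup\{c_j,y_j:j\le q\}$. For $b\in F\setminus\{a\}$, set
\[
Z_{jk}=R^{F^+}_{y_jy_k},\qquad U_j=R^{F^+}_{y_jb},
\]
\[
\tau=\sum_{j\ne k}\big(|Z_{jk}|+|Z_{jj}Z_{kk}|\big),\qquad
\kappa=\sum_{l\ne k}\sum_j|U_l|\,|Z_{jk}| .
\]

\begin{lemma}\label{vertex}
There is a constant $c_0>0$ such that
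\begin{align}
R^F_{aa}&=m^2\sum_{j,k}Z_{jk}+\cO\big(\min(\tau,\|Z\|^2)\big),\label{v1}\\
R^F_{ab}\one_{\tau\le c_0}&=-m\sum_jU_j+\cO(\kappa),\label{v2}\\
R^F_{bb}&=R^{F^+}_{bb}+\cO(\|Z\|^2+\|U\|^2).\label{v3}
\end{align}
\end{lemma}

\begin{proof}
In $R^{F^+}$, the half-edges at $v$ form a separate block, with $0$ on the diagonal and $m$ elsewhere. Let $\Omega=\one\one^T-1$, of size $q$. By \eqref{res}, a column $u$ of $R^F$ and the corresponding column $u^+$ of $R^{F^+}$ satisfy
\[
u_a=u^+_a-m\one^Tu_y,\qquad u_c=u^+_c-m\Omega u_y,\qquad u_y=u^+_y-Zu_c,
\]
where $u_y=(u_{y_j})_j$ and $u_c=(u_{c_j})_j$. Now $\|Z\Omega Z\|\ll\min(\tau,\|Z\|^2)$. When this norm is small, $(mZ\Omega)^2$ is small, so $1-mZ\Omega$ has a bounded inverse. In that case
\[
R^F_{aa}=m^2\one^T(1-mZ\Omega)^{-1}Z\one,\qquad R^F_{ab}=-m\one^T(1-mZ\Omega)^{-1}U,
\]
and $R^F_{bb}=R^{F^+}_{bb}+\cO(\|U\|^2)$. Since $\|Z\Omega U\|\ll\kappa$, the three estimates hold when $\tau\le c_0$. When $\tau>c_0$, \eqref{v1} and \eqref{v3} follow from boundedness, and \eqref{v2} from $\tau\|U\|\ll\kappa$.
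\end{proof}

\section{The switching coupling}

Independently of $J$, draw $D+8$ independent uniform elements of each $H_t$, called \emph{samples}. From now on, $F$ is the union of their edges and $\cE$ is the event that these edges are distinct. We put $T=R^F_{FF}$ on $\cE$, and $T=0$ otherwise. The probability $\P(\cE\mid J)=1-\cO(1/n)$ does not depend on $J$.

We sometimes single out a sample $a$. Let $c_1,\dots,c_q$ be the other half-edges at $v=v(a)$, let $F^+=F\cup\bigcup_je(c_j)$, and let $\cE^+$ be the event that the samples and the $c_j$ lie on distinct edges. On $\cE^+$, let $T^+$ be the restriction of $R^{F^+}$ to the elements of $F^+$ which are not at $v$; otherwise let $T^+=0$. If $\ell$ is the number of loops, then $\E\ell^2\ll1$ and $\P((\cE^+)^c\mid J)\ll(1+\ell)/n$.

Let $\pi$ be a product of disjoint transpositions, each exchanging two samples of the same type. The associated \emph{switching} is $\tilde J=\pi J\pi$ on $\cE$, and $\tilde J=J$ otherwise. Given the samples, $J\mapsto\tilde J$ is an involution, so it preserves the law of $J$. It also preserves $\cE$, $F$ and $R^F$. We define switchings on $\cE^+$ in the same way, allowing $\pi$ to move the $c_j$ as well. They preserve $\cE^+$, $F^+$ and $R^{F^+}$.

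Two switchings play a special role. The \emph{edge switching} uses $\pi=(a\ b)$, for two samples of the same type, so that $\tilde Ja=b'$. The \emph{vertex switching} uses $\pi=\prod_j(c_j\ c_j^*)$, where the $c_j^*$ are samples other than $a$, with the types of the $c_j$. Then
\[
\tilde Jc_j=y_j:=Jc_j^*,
\]
and given $J$, the $y_j$ are independent and uniform in their types. Let $b$ be one more sample. Lemma~\ref{vertex}, applied to $\tilde J$, expresses $\tilde T_{aa}$, $\tilde T_{ab}$ and $\tilde T_{bb}$ on $\cE^+$ in terms of $Z_{jk}=T^+_{y_jy_k}$ and $U_j=T^+_{y_jb}$.

Let $B_{tu}$ be the number of $y_j$ of type $u$ when $a$ has type $t$. Then $B=(q)$ in the configuration model, and $B_{tu}=\one_{u\ne\bar t}$ in the permutation model. So $B$ is symmetric, with eigenvalue $q$ on constant vectors and norm at most $1$ on their orthogonal complement. In particular,
\begin{equation}\label{stab}
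\|(1-m^2B)^{-1}\|\ll1 .
\end{equation}

Put $\eps=1/(n\bar\eta)$ and $\xi_a=R^{e(a)}_{aa}$. Let $\mu_t$ be the average of $\xi_a$ over $H_t$, and define the bounded quantities
\[
s_1=\frac1{|H|}\sum_a|\xi_a|^2,\qquad s_2=\frac1{|H|}\sum_a|R^{e(a)}_{aa'}|^2,\qquad s=s_1+s_2 .
\]
By Lemma~\ref{bounds}(iv), a switching changes $s$ and $\mu_t$ by $\cO(\eps)$.

Fix $J$ and a cut set $W$, and let $\E_e$ be the average over the edge $e$ of a uniform element of some $H_t$. Lemma~\ref{bounds} gives
\begin{gather}
\E_e\|R^W_{We}\|^2\ll\eps,\qquad \E_e\|R^{W\cup e}_{We}\|^2\ll\eps,\label{q1}\\
\E_e\|R^{W\cup e}_{ee}-R^e_{ee}\|\ll\eps,\qquad \E_e\|R^{W\cup e}_{ee}\|^2\ll s+\eps .\label{q2}
\end{gather}
The first bound in \eqref{q1} also holds when $e$ is replaced by the union of the edges at a uniform vertex.

\begin{proposition}\label{local}
For all $\eta>0$, we have $\E s\ll\eps$ and $\E s^3\ll\eps^{3/2}$.
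\end{proposition}

\begin{proof}
We may assume that $\eps$ is small. For a nonnegative $\mathcal C^1$ function $\chi$, put
\[
\chi^*(r)=\sup_{|r'-r|\le C\eps}\big(\chi(r')+|\chi'(r')|\big),\qquad
\mathcal R=\E[s^2\chi(s)]+\eps\,\E[\chi^*(s)^2]^{1/2},
\]
where $C\eps$ bounds the change of $s$ under a switching. We first prove that
\begin{equation}\label{self}
\E[s\chi(s)]\le C_1\mathcal R,
\end{equation}
with $C_1$ independent of $\chi$ and $\eta$.

Apply the vertex switching at a sample $a$ of type $t$. By \eqref{v1},
\begin{equation}\label{diagrec}
\tilde T_{aa}=m^2\sum_j\xi_{y_j}+\cO\Big(\sum_{j\ne k}|\xi_{y_j}\xi_{y_k}|+\Delta\Big),
\end{equation}
where
\[
\Delta=\sum_j|Z_{jj}-\xi_{y_j}|+\sum_{j\ne k}|Z_{jk}|+\one_{(\cE^+)^c}.
\]
By \eqref{q1} and \eqref{q2}, $\E[\Delta^2\mid J]\ll(1+\ell)\eps$. Also, by \eqref{q2}, the conditional means of $T_{aa}$ and $|T_{aa}|^2$ given $J$ are within $\cO(\eps)$ of the averages of $\xi$ and $|\xi|^2$ over $H_t$.

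Let $\nu=(1-m^2B)\mu$. The variables $T_{aa}\bar\nu_t\chi(s)$ and $\tilde T_{aa}\overline{\tilde\nu_t}\chi(\tilde s)$ have the same expectation. Replacing $\tilde\nu_t,\tilde s$ by $\nu_t,s$ costs $\cO(\mathcal R)$. Averaging \eqref{diagrec} over the samples, we obtain
\[
\E[|\nu_t|^2\chi(s)]\ll\E\Big[\big(s+\sqrt{(1+\ell)\eps}\,\big)|\nu_t|\chi(s)\Big]+\mathcal R .
\]
By Cauchy--Schwarz and \eqref{stab}, $\E[\|\mu\|^2\chi(s)]\ll\mathcal R$.

Next apply the same argument to $|T_{aa}|^2\chi(s)$ and average over $t$. The $y_j$ are conditionally independent, $|m|^4\le q^{-2}$, and the columns of $B$ sum to $q$. Using $|u+u'|^2\le\frac32|u|^2+3|u'|^2$, we get
\[
\E[s_1\chi(s)]\le\frac3{2q}\E[s_1\chi(s)]+\cO\big(\E[\|\mu\|^2\chi(s)]+\mathcal R\big).
\]
Since $q\ge2$, this gives $\E[s_1\chi(s)]\ll\mathcal R$. Finally, the edge switching and \eqref{q1} give
\[
\E[|T_{aa'}|^2\chi(s)]=\E[|T_{ab'}|^2\chi(\tilde s)]\ll\mathcal R .
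\]
With \eqref{q2}, this bounds $\E[s_2\chi(s)]$ and proves \eqref{self}.

Let $\delta=1/(2C_1)$. If $\chi$ vanishes on $[\delta,\infty)$, then \eqref{self} implies $\E[s\chi(s)]\ll\eps\,\E[\chi^*(s)^2]^{1/2}$. Taking $\chi=1$ on $[0,3\delta/4]$ gives
\[
\E[s\one_{s\le3\delta/4}]\ll\eps .
\]
Now take $\chi(r)=r^2$ on $[0,\delta/2]$ and $\chi=0$ on $[2\delta/3,\infty)$. Then $\chi^*(s)\ll(s+\eps)\one_{s\le3\delta/4}$, so
\[
\E[s^3\one_{s\le\delta/2}]\ll\eps^{3/2}.
\]
In particular $\P(\delta/4\le s\le\delta/2)\ll\eps^{3/2}$.

By Lemma~\ref{bounds}(i), $s\le\delta/4$ once $\Im z$ exceeds a constant. Below this height, $s$ varies by at most $\delta/4$ between consecutive heights $\eta(1+c)^j$, for a small constant $c$. Thus, if $s(z)>\delta/2$, then $s\in[\delta/4,\delta/2]$ at one of these heights. Summing over them gives $\P(s>\delta/2)\ll\eps^{3/2}$, and the proposition follows.
\end{proof}

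\section{Fourth moments}

Fix a large constant $\eta_0$. From now on, unless otherwise stated,
\[
1/n\le\eta\le\eta_0,\qquad \eps=\frac1{n\eta},\qquad \theta=\eps+\eta .
\]
This modifies $\eps$ only by a bounded factor. We write $u\approx u'$ if $u-u'\ll\eps\theta^c$ for some absolute constant $c\in(0,1)$, which may decrease from line to line. For example, $1/n\approx0$.

A random variable is \emph{negligible} if its second absolute moment is $\approx0$. The product of a negligible variable and a variable with second moment $\cO(\eps)$ has first absolute moment $\approx0$. A bounded negligible variable has fourth absolute moment $\approx0$.

An \emph{endpoint} is a sample or its partner. When dealing with $T^+$, we exclude $a$ and $a'$. For endpoints $x,y$ coming from different samples, let
\[
\zeta_{xy}=R^{e(x)\cup e(y)}_{xy}\,\one_{e(x)\ne e(y)} .
\]
Every entry of $T$ or $T^+$ has the law of a diagonal entry at an endpoint, or of an entry between endpoints coming from different samples. Indeed, for each index of the form $h'$, with $h$ a sample or one of the $c_j$, we may exchange $h$ with an unused sample of the same type.

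\begin{lemma}\label{second}
We have $\E\|T\|^2+\E\|T^+\|^2\ll\eps$. For endpoints $x,y$ coming from different samples,
\begin{equation}\label{zeta}
\E[|\zeta_{xy}|^2\mid J,x]\ll\eps,\qquad \E\big|\E[\zeta_{xy}\mid J,x]\big|^2\ll\eps^2,
\end{equation}
and $T_{xy}-\zeta_{xy}$ and $T^+_{xy}-\zeta_{xy}$ are negligible.
\end{lemma}

\begin{proof}
The bounds on $T$ and $T^+$, and the first part of \eqref{zeta}, follow from \eqref{q1}, \eqref{q2} and Proposition~\ref{local}. Put $e=e(x)$ and $f=e(y)$. If $e\ne f$, then
\[
\zeta_{xy}=R^e_{xy}+R^e_{xf}JR^{e\cup f}_{fy}.
\]
By Lemma~\ref{bounds}(ii) and Cauchy--Schwarz, the average of this expression over $y$ is $\cO(1/n+\sqrt{\eps(s+\eps)})$. This proves the second part of \eqref{zeta}.

Let $W$ be the part of the cut set generated by the other samples. Given $J$, the sets $e,f,W$ are independent. The complement of $\cE$, or of $\cE^+$, has probability $\cO(1/n)$. On the event itself, \eqref{res} and Lemma~\ref{bounds} bound the difference under study by
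\[
\|R^{e\cup f}_{xW}\|\,\|R^{e\cup f\cup W}_{Wy}\|
\ll\|R^e_{xW}\|\,\|R^{e\cup W}_{Wf}\|+\|R^e_{xf}\|\,\|R^{e\cup f}_{fW}\| .
\]
Square each term and use \eqref{q1} twice. For the first term, average over $f$ and then over $W$; for the second, use the opposite order. Both expectations are $\cO(\eps^2)$.
\end{proof}

\begin{proposition}\label{fourth}
We have $\E\|T\|^4+\E\|T^+\|^4\approx0$. For each endpoint $x$, the variables $T_{xx}-\xi_x$ and $T^+_{xx}-\xi_x$ are negligible. After the vertex switching, so are
\begin{equation}\label{rec}
\tilde T_{ab}+m\sum_j\zeta_{y_jb},\qquad
\tilde T_{aa}-m^2\sum_j\xi_{y_j}-m^2\sum_{j\ne k}\zeta_{y_jy_k},\qquad
\tilde T_{bb}-\xi_b .
\end{equation}
\end{proposition}

\begin{proof}
\emph{The off-diagonal recursion.} Consider a term $|U_l||Z_{jk}|$ of $\kappa$, so that $k\ne l$. Up to a negligible error, we may replace $U_l$ by $\zeta_{y_lb}$, which does not involve $y_k$. Averaging first over $y_k$ gives
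\[
\E|\zeta_{y_lb}Z_{jk}|^2\ll\E\big[|\zeta_{y_lb}|^2(s+\eps)\big]\ll\eps^2 .
\]
Thus $\kappa$ is negligible. By \eqref{v2}, so is $\tilde T_{ab}\one_{\tau\le c_0}+m\sum_j\zeta_{y_jb}$.

To remove the indicator, let $M_p$ be the average of $\E|\zeta_{xy}|^p$ over the types of $x$ and $y$. For $j\ne k$, conditional independence and \eqref{zeta} give $\E[\zeta_{y_jb}\overline{\zeta_{y_kb}}]\ll\eps^2$. Hence, on average over the types of $a$ and $b$,
\[
\E\big[|\tilde T_{ab}|^2\one_{\tau\le c_0}\big]\approx q|m|^2M_2\approx M_2\approx\E|T_{ab}|^2=\E|\tilde T_{ab}|^2 .
\]
Therefore $\tilde T_{ab}\one_{\tau>c_0}$ is negligible, and so is the first variable in \eqref{rec}.

\emph{Off-diagonal moments.} For bounded numbers $u_1,\dots,u_q$,
\begin{equation}\label{four}
\Big|\sum_ju_j\Big|^4\le\sum_j|u_j|^4+\cO\Big(\sum_{j\ne k}|u_j|^2|u_k|\Big).
\end{equation}
For $u_j=\zeta_{y_jb}$, the error has expectation $\cO(\eps^{3/2})$, by conditioning on $(J,b)$. The recursion just proven and $|u+u'|^4\le\frac32|u|^4+\cO(|u'|^4)$ now give
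\[
M_4\le\tfrac32\,q|m|^4M_4+\cO(\eps\theta^c).
\]
Since $\frac32q|m|^4\le\frac34$, we get $M_4\approx0$. So all the off-diagonal entries of $T$ and $T^+$ have fourth moment $\approx0$.

\emph{Diagonal moments.} Let $e=e(x)$ and let $W$ be the rest of $F$. On $\cE$, the bounded variable $T_{xx}-\xi_x$ equals $R^e_{xW}JT_{Wx}$. By H\"older's inequality,
\begin{align*}
\E|T_{xx}-\xi_x|^2&\ll\frac1n+\E\big(\|R^e_{xW}\|\,\|T_{Wx}\|\big)^{4/3}\\
&\ll\frac1n+\eps^{2/3}\big(\E\|T_{Wx}\|^4\big)^{1/3}\approx0 .
\end{align*}
The same proof applies to $T^+$. Consequently $\E\Delta^4\approx0$ in \eqref{diagrec}. For $j\ne k$, Proposition~\ref{local} gives
\[
\E|\xi_{y_j}|^2|\xi_{y_k}|\ll\E s^{3/2}\le(\E s)^{3/4}(\E s^3)^{1/4}\ll\eps^{9/8}.
\]
Let $M$ be the average of $\E|\xi_x|^4$ over the types. Then \eqref{diagrec} and \eqref{four} yield $M\le\frac32q|m|^8M+\cO(\eps\theta^c)$, so $M\approx0$.

This proves the fourth moment bound. In particular $\|T^+\|^2$ is negligible, and the last two claims in \eqref{rec} follow from \eqref{v1} and \eqref{v3}.
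\end{proof}

\section{Large values of the Green function}

The entries of $R$ in \eqref{YR} can be as large as $1/\eta$. We need to show that such values contribute little. The first step is a crude bound, in which the point is that the exponent of $n$ exceeds $1$.

\begin{lemma}\label{atom}
Let $v$ be a uniform vertex. Let $F_0$ be empty, or the edge of an independent uniform element of some $H_t$. There is a constant $C$ such that, for $\eta\le1$,
\[
\P(|G^{F_0}_{vv}|>C)\ll n^{-3/2}\eta^{-8}.
\]
\end{lemma}

\begin{proof}
If $F_0$ touches $v$, then $G^{F_0}_{vv}$ is bounded. Two loops at $v$ have probability $\cO(n^{-2})$. We discard both events.

For each half-edge $h$ at $v$, choose an independent uniform $h^*$ of the same type, and put $f_h=e(h^*)$. Given $J,v,F_0$, the edges $f_h$ are distinct, differ from $F_0$ and avoid $v$ with probability at least $1/2$. On this event, conjugate $J$ by the product of the transpositions $(h\ h^*)$ over those $h$ which are not on a loop. This is an involution preserving the event, the loops at $v$, and $F_0$. So it suffices to bound the probability that the event holds and $|\tilde G^{F_0}_{vv}|>C$.

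Call \emph{pieces} the edges $f_h$, the set $F_0$, and the union of the edges at $v$. They are independent given $J$. Fix a small $\delta>0$. Two pieces are \emph{neighbors} if $|R_{xy}|>\delta\eta$ for some $x$ in one and $y$ in the other. Since $\|R\|\ll1/\eta$, this has probability $\cO(p)$ given $J$ and either piece, where $p=n^{-1}\eta^{-4}$. Say that $f=f_h$ is \emph{clean} if $h$ is not on a loop, $f$ has no neighbor, and $\|R^f_{ff}\|\le\delta$.

Suppose that $f=f_h$ is clean, and let $W$ be the union of the other pieces. Let $\hat R$ be the matrix associated with $\tilde J$ when $F_0$ and the four half-edges of $f\cup e(h)$ are cut. The matrix $\hat R^{-1}-(R^f)^{-1}$ is bounded and supported on $W\times W$. Also $\|R^f_{fW}\|\ll\|R_{fW}\|\ll\delta\eta$, by Lemma~\ref{bounds}(iii). As $\|\hat R\|\ll1/\eta$, the rows of $\hat R-R^f$ indexed by $f$ are $\cO(\delta)$.

Let $\hat T$ be the restriction of $\hat R$ to $f\cup e(h)$. It is bounded, and its rows and columns indexed by $f$ are $\cO(\delta)$. Since $\tilde J$ exchanges $f$ and $e(h)$, we get $\hat T\tilde J\hat T=\cO(\delta)$. So $1+\tilde J\hat T$ has a bounded inverse. By \eqref{res} and \eqref{RG}, $\tilde G^{F_0}_{vv}$ is bounded.

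It remains to estimate the probability that no $f_h$ is clean. Suppose first that there is no loop at $v$. As $D\ge3$, one of the following occurs:
\begin{itemize}
\item there are two distinct pairs of neighbors;
\item there is one pair, and some $f=f_h$ outside it has $\|R^f_{ff}\|>\delta$;
\item three of the $f=f_h$ have $\|R^f_{ff}\|>\delta$.
\end{itemize}
Given $J$, these events have probability $\cO(p^2+ps+s^3)$. If there is one loop at $v$, at least one half-edge is not on it, and this case contributes $\cO((p+s)\ell/n)$. By Proposition~\ref{local}, the total is
\[
\cO\big(p^2+p\eps+\eps^{3/2}+(p+\eps^{1/2})/n\big)=\cO(n^{-3/2}\eta^{-8}).\qedhere
\]
\end{proof}

\begin{proposition}\label{tail}
Let $F_0$ be empty or the edge of a sample, and put $\Gamma=1+\max_{x,y\in F}|G^{F_0}_{xy}|$. Then $\E[\Gamma\one_{\|T\|>1/2}]\approx0$.
\end{proposition}

\begin{proof}
We may assume $\eta\le1$. Fix $\Re z$ and view all quantities as functions of the height $r=\Im z\le1$. We have $\partial_zG^{F_0}=G^{F_0}(1+(\partial_zm)Q\Pi_{F_0}Q^T)G^{F_0}$, so \eqref{ward} gives
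\begin{equation}\label{mono}
|\partial_rG^{F_0}_{xy}|\le\big(r^{-1}+\cO(1)\big)\big(\Im G^{F_0}_{xx}\,\Im G^{F_0}_{yy}\big)^{1/2}.
\end{equation}
By Gronwall's lemma, $\Gamma(\eta)\ll(r/\eta)\Gamma(r)$ for $r\ge\eta$, and each $|G^{F_0}_{xx}|$ satisfies the same inequality.

On $\cE$, if $\|T(r)\|\le1/2$, then $\Gamma(r)\ll1$ by \eqref{res} and \eqref{RG}. Hence, for a large constant $C_2$ and $C_2\le u\le C_2/\eta$, Proposition~\ref{fourth} at height $u\eta/C_2$ gives
\begin{equation}\label{t1}
\P(\cE,\ \Gamma(\eta)>u)\ll\frac\eps u\Big(\frac\eps u+u\eta\Big)^c .
\end{equation}

Let $r_1=\min(1,\theta^{1/10})$. Since $\theta\ge n^{-1/2}$, we have $r_1\ge n^{-1/20}$, and also $r_1\ge\sqrt\eta$. By Lemma~\ref{atom}, outside an event of probability $\cO(n^{-11/10})$, all the $G^{F_0}_{xx}(r_1)$ with $x\in F$ are bounded. In that case, integrating \eqref{mono} gives
\[
\Gamma(\eta)\ll\frac1{r_1}+\int_\eta^{r_1}\frac{r_1}{r^2}\,dr\ll\frac{r_1}\eta .
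\]
So $\Gamma(\eta)\le C_2r_1/\eta$ there, if $C_2$ is large enough.

Since $\Gamma\ll1/\eta$ always, the exceptional event contributes $\cO(\eps n^{-1/10})$. The integral of \eqref{t1} over $C_2\le u\le C_2r_1/\eta$ is $\cO(\eps(\eps^c+r_1^c))$. The values $u\le C_2$ contribute at most $C_2\P(\|T\|>1/2)$. All three terms are $\approx0$.
\end{proof}

\section{The loop equation}

Let $\Phi$ be a function of $J$ with $|\Phi|\le1$, and consider the edge switching of two samples $a,b$. By \eqref{res},
\[
R_{FF}=T-TJT+\cO(\|T\|^3)\qquad\text{on }\cE\cap\{\|T\|\le1/2\}.
\]
Proposition~\ref{tail} controls the rest of $\cE$, and $\E\|T\|^3\approx0$ by Cauchy--Schwarz. In particular $\E[\|R_{FF}\|\one_\cE]\ll1$.

Given $J$, $a$ and $\cE$, the half-edge $b'$ is uniform among those of its type outside $e(a)$. Lemma~\ref{bounds}(ii) therefore gives $\E[R_{ab'}\Phi\one_\cE]\ll1/n$. Moreover, $\E[T_{aa'}\Phi]=\E[T_{ab'}\tilde\Phi]$ by the switching. Subtracting the expansions of $R_{aa'}$ and $R_{ab'}$, we obtain
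\begin{equation}\label{key}
\P(\cE)\,\E[R_{aa'}\Phi]\approx\E\big[T_{ab'}(\tilde\Phi-\Phi)\big]-\E\big[\big((TJT)_{aa'}-(TJT)_{ab'}\big)\Phi\big].
\end{equation}

\begin{proposition}\label{L1}
For $0<\eta\le\eta_0$, we have $\E|Y(z)|\ll1/\eta$.
\end{proposition}

\begin{proof}
Suppose first that $\eta\ge1/n$, and take $\Phi=\bar Y(|Y|^2+\eta^{-2})^{-1/2}$. The logarithmic derivative of \eqref{det} gives $\tilde Y-Y\ll\|\partial_zT\|$ when $\|T\|\le1/2$. Hence, in all cases,
\[
\tilde\Phi-\Phi\ll\|T\|+\eta\|\partial_zT\| .
\]
By Lemma~\ref{second} and Cauchy's formula, this has second moment $\cO(\eps)$. So the right side of \eqref{key} is $\cO(\eps)$, and \eqref{YR} gives $\E[Y\Phi]\ll1/\eta$. We conclude by using $|Y|\le Y\Phi+1/\eta$.

For $\eta<1/n$, comparing the terms one by one gives
\[
|\tr G(z)|\le\Big(1+\frac1{n\eta}\Big)|\tr G(\Re z+i/n)|,
\]
whose expectation is $\cO(1/\eta)$.
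\end{proof}

Call $\Phi$ \emph{admissible} if $|\Phi|\le1$ and $\E|\tilde\Phi-\Phi|^2\ll\eps$, both for the vertex switchings and for all the switchings on $\cE$. In the next lemma, $z$ and $w$ have real parts in $I$, and their imaginary parts have moduli in $[1/n,\eta_0]$ which are comparable up to a fixed factor. We write $m_1=m(z)$ and $m_2=m(w)$.

\begin{lemma}\label{two}
Let $\Phi$ be admissible and let $x,y,\hat x,\hat y$ be endpoints. If $\{x,y\}\ne\{\hat x,\hat y\}$, then
\[
\E[T_{xy}(z)T_{\hat x\hat y}(w)\Phi]\approx0 .
\]
If $x\ne y$, then
\[
\E[T_{xy}(z)T_{xy}(w)\Phi]\approx
\begin{cases}
0&\text{if }\Im z\,\Im w>0,\\[4pt]
\dfrac{q(m_1-m_2)}{nD(z-w)}\,\E\Phi&\text{if }\Im z\,\Im w<0 .
\end{cases}
\]
\end{lemma}

\begin{proof}
In the expectation of $\Phi$ times two entries of $T$ or of $\tilde T$, replacing $\Phi$ by $\tilde\Phi$ costs $\cO((\eps\,\E\|T\|^4)^{1/2})\approx0$. After a switching, we may thus assume that distinct endpoints among $x,y,\hat x,\hat y$ come from different samples. We may then replace the entries of $T$ by the corresponding $\zeta$ or $\xi$.

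Suppose that the two pairs differ and that one of them is off-diagonal. That pair has an index which does not occur in the other one. Averaging over this index and using \eqref{zeta} gives $\cO(\eps^{3/2})$.

If the pairs differ and both are diagonal, let $\Xi_{tu}=\E[\xi_x(z)\xi_{\hat x}(w)\Phi]$, where $t,u$ are the types of $x,\hat x$. The vertex switching, \eqref{rec} and the preceding case give $\Xi\approx m_1^2B\Xi$. So $\Xi\approx0$ by \eqref{stab}.

Now let $\Theta_{tu}=\E[\zeta_{xy}(z)\zeta_{xy}(w)\Phi]$, where $t,u$ are the types of $x,y$. The same argument gives
\[
\Theta\approx m_1m_2B\Theta .
\]
The matrix $\Theta$ is symmetric, and $m_1m_2B$ has norm at most $1/2$ on the vectors with zero sum. Hence all the entries of $\Theta$ are $\approx$ their average $\Theta_0$, and $(1-qm_1m_2)\Theta_0\approx0$. If $z$ and $w$ lie in the upper half-plane, the arguments of $m_1,m_2$ stay in a compact subset of $(0,\pi)$. Then $|1-qm_1m_2|\gg1$ and $\Theta_0\approx0$. The lower half-plane is identical.

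Suppose finally that $z$ and $w$ lie in opposite half-planes, and put $e=e(x)$. We claim that $(R^e_{xy}-T_{xy})\one_\cE$ is negligible. If $\|T\|\le1/2$, it is $\cO(\|T\|^2)$ by \eqref{res}. Otherwise we use
\begin{equation}\label{psi}
R^e_{xy}=G^e_{xy}+mG^e_{xy'}\qquad(y\notin e),
\end{equation}
which is a case of \eqref{RG}. By \eqref{ward} it gives $|R^e_{xy}|^2\ll\Gamma$, with $F_0=e$, and Proposition~\ref{tail} proves the claim. Therefore, with $x$ uniform in $H$,
\begin{equation}\label{theta}
\Theta_0\approx\frac1{nD}\,\E\Big[\Phi\sum_{y\notin e}R^e_{xy}(z)R^e_{xy}(w)\Big].
\end{equation}

Write $G_1=G^e(z)$ and $G_2=G^e(w)$. Their entries between the vertices of $e$ are bounded, and $A-A^e$ is supported on these vertices. By \eqref{psi}, the sum in \eqref{theta} equals
\begin{multline*}
\big[G_1\big(D(1+m_1m_2)+(m_1+m_2)A\big)G_2\big]_{xx}+\cO(1)\\
=\big(D(1+m_1m_2)+(m_1+m_2)z\big)[G_1G_2]_{xx}+\cO(1).
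\end{multline*}
We have $G_1-G_2=G_1\big(z-w+(m_1-m_2)Q\Pi_eQ^T\big)G_2$, and $(1-m^2)G^e_{ee}=m+R^e_{ee}$. Hence
\[
(z-w)[G_1G_2]_{xx}=\frac{m_1-m_2}{(1-m_1^2)(1-m_2^2)}+\cO\big(\|R^e_{ee}(z)\|+\|R^e_{ee}(w)\|\big).
\]
From $z=-1/m_1-qm_1$ and $w=-1/m_2-qm_2$, we get
\begin{equation}\label{close}
1-qm_1m_2=\frac{m_1m_2(z-w)}{m_1-m_2}\ll|z-w|
\end{equation}
and
\begin{multline*}
D(1+m_1m_2)+(m_1+m_2)z\\
=q(1-m_1^2)(1-m_2^2)+(1-qm_1m_2)\Big(m_1m_2-\frac{m_2}{m_1}\Big).
\end{multline*}
Since $|z-w|\ge\eta$ and $\E\|R^e_{ee}\|\ll\eps^{1/2}$, the sum in \eqref{theta} is $q(m_1-m_2)/(z-w)$ up to an error of mean modulus $\cO(1+\eps^{1/2}/\eta)$. After division by $nD$, this error is $\approx0$.
\end{proof}

\begin{proposition}\label{loop}
Fix $k$ and $\Lambda$. Let $z,w_1,\dots,w_k$ have real parts in $I$, and imaginary parts in $[1/n,\eta_0]$ within a factor $\Lambda$ of each other. For complex numbers $|\gamma_j|\le\Lambda$, put
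\[
X=\sum_j\big(\gamma_jL(w_j)+\bar\gamma_jL(\bar w_j)\big),\qquad \Phi=e^{iX}\one_\cS .
\]
Then
\begin{align*}
\E[Y(z)\Phi]&=2i\sum_j\frac{\bar\gamma_j}{z-\bar w_j}\,\E\Phi+\cO(\theta^c/\eta),\\
\E[Y(\bar z)\Phi]&=2i\sum_j\frac{\gamma_j}{\bar z-w_j}\,\E\Phi+\cO(\theta^c/\eta).
\end{align*}
\end{proposition}

\begin{proof}
We first describe the effect of a switching on $\Phi$. Suppose that $J$ is simple and $\tilde J$ is not. Then two of the independently chosen objects, namely the sampled edges and possibly the set of edges at $v$, are within graph distance $1$. This has probability $\cO(1/n)$. As switchings are involutions, $\P(\one_\cS\ne\tilde\one_\cS)\ll1/n$.

Fix a small $\delta>0$. Let $\mathcal B$ be the event that $\|T(w_j+ir)\|>\delta$ for some $j$ and some $r\ge0$, with $T^+$ in place of $T$ for a vertex switching. By Lemma~\ref{bounds}(i), it is enough to test the threshold $\delta/2$ on a geometric sequence of heights $h$ between $\Im w_j$ and $\eta_0$, provided $\eta_0$ is large. Proposition~\ref{fourth} gives
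\[
\P(\mathcal B)\ll\sum_h\frac1{nh}\Big(\frac1{nh}+h\Big)^c\approx0 .
\]
Outside $\mathcal B$, we can take logarithms in \eqref{det} by means of the power series. The branch is correct by continuity from $w_j+i\infty$. For a switching on $\cE$, this gives
\begin{equation}\label{dL}
\tilde L(w)-L(w)=\tr\big((\tilde J-J)T(w)\big)+\cO(\|T(w)\|^2),\qquad w\in\{w_j,\bar w_j\}.
\end{equation}
For a vertex switching, both $J$ and $\tilde J$ match each half-edge at $v$ to a half-edge elsewhere. So the trace and the square of $JR^{F^+}_{F^+F^+}$ are $\cO(\|T^+\|)$, and likewise for $\tilde J$. Thus $\tilde L(w)-L(w)\ll\|T^+(w)\|$. With Lemma~\ref{second}, these estimates show that $\Phi$ is admissible.

We now evaluate \eqref{key}. Expanding $(TJT)_{aa'}$ and $(TJT)_{ab'}$ gives products of two distinct entries of $T(z)$, and the single square $T_{aa'}(z)^2$. By Lemma~\ref{two}, the last expectation in \eqref{key} is $\approx0$.

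For the edge switching, the trace in \eqref{dL} is $2(T_{ab'}+T_{ba'}-T_{aa'}-T_{bb'})$. Expand $e^{i(\tilde X-X)}$ to first order. After multiplication by $T_{ab'}(z)$, the remainder and the exceptional events contribute $\approx0$. By Lemma~\ref{two}, only the products $T_{ab'}(z)T_{ab'}(\bar w_j)$ survive, so
\[
\P(\cE)\,\E[R_{aa'}\Phi]\approx2i\sum_j\bar\gamma_j\,\frac{q\,(m(z)-m(\bar w_j))}{nD\,(z-\bar w_j)}\,\E\Phi .
\]
We insert this in \eqref{YR}. With $m_1=m(z)$ and $m_2=m(\bar w_j)$, \eqref{close} gives
\[
-\frac{m_1}{1-qm_1^2}\,q(m_1-m_2)=1-\frac{1-qm_1m_2}{1-qm_1^2}=1+\cO(|z-\bar w_j|).
\]
This proves the first formula. The second follows by changing $X$ to $-X$ and conjugating.
\end{proof}

\section{Proof of Theorem~\ref{main} (i)}

For $\Im\omega>0$, let $\mathcal G_n(\omega)=\delta_nY(E+\delta_n\omega)$. By Proposition~\ref{L1}, for bounded $\omega$ and large $n$,
\begin{equation}\label{tight}
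\E[|\mathcal G_n(\omega)|\mid\cS]\ll1/\Im\omega .
\end{equation}
So these random analytic functions are tight for locally uniform convergence. We show that, given $\cS$, they converge in law to
\[
\mathcal G(\omega)=\sqrt2\int_0^\infty e^{iu\omega}\sqrt u\,dW_u,
\]
where $W$ is a complex Brownian motion with $\E|W_u|^2=u$. This Gaussian function satisfies
\[
\E[\mathcal G(\omega)\mathcal G(\omega')]=0,\qquad
\E[\mathcal G(\omega)\overline{\mathcal G(\omega')}]=-\frac2{(\omega-\bar\omega')^2}.
\]

Fix points $\omega_j$ of the upper half-plane and complex numbers $\gamma_j$ with $\sum_j\gamma_j=0$. Put
\[
X_n=2\Re\sum_j\gamma_jL(E+\delta_n\omega_j)=-2\Re\sum_j\gamma_j\int_i^{\omega_j}\mathcal G_n(\omega)\,d\omega .
\]
Define $X_\infty$ by the last expression with $\mathcal G$ in place of $\mathcal G_n$. Then $\E[\mathcal G(\omega)X_\infty]=2\sum_j\bar\gamma_j/(\omega-\bar\omega_j)$.

Let $\varphi_n(\lambda)=\E[e^{i\lambda X_n}\mid\cS]$. At the scale $\delta_n$ we have $\theta\to0$. Proposition~\ref{loop} therefore gives, locally uniformly in $\omega$ and $\lambda$,
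\[
\E[\mathcal G_n(\omega)e^{i\lambda X_n}\mid\cS]=i\lambda\,\E[\mathcal G(\omega)X_\infty]\,\varphi_n(\lambda)+o(1),
\]
and the same formula with $\mathcal G_n$ and $\mathcal G$ conjugated. Integrating in $\omega$, we get
\[
\varphi_n'(\lambda)=-\lambda\,\E[X_\infty^2]\,\varphi_n(\lambda)+o(1).
\]
Hence $X_n\to X_\infty$ in law. This identifies the finite-dimensional laws of the primitive of any limit point of $\mathcal G_n$, and proves that $\mathcal G_n\to\mathcal G$.

Now let $f^\sharp(x+iy)=(f(x)+iyf'(x))\chi(y)$, where $\chi$ is smooth, even, compactly supported and equal to $1$ near $0$. By the Helffer--Sj\"ostrand formula, the centered statistic in (i) equals
\[
\frac2\pi\Re\int_{\Im\omega>0}\bar\partial f^\sharp(\omega)\,\mathcal G_n(\omega)\,d^2\omega .
\]
Since $\bar\partial f^\sharp\ll\Im\omega$, the bound \eqref{tight} shows that the region $\Im\omega\le h$ contributes $\cO(h)$ in $L^1$, uniformly in $n$. The same is true for $\mathcal G$. So the statistic converges in law to the same integral of $\mathcal G$. By Stokes' formula, this limit is
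\[
\Re\,\frac{\sqrt2}{i\pi}\int_0^\infty\hat f\Big(-\frac u{2\pi}\Big)\sqrt u\,dW_u .
\]
It is a centered Gaussian variable of variance $2\int_{\mathbb R}|\lambda||\hat f(\lambda)|^2d\lambda$. \qed

\section{Proof of Theorem~\ref{main} (ii)}

We let the imaginary part decrease from $\eta_0$ to $1/n$, so that Proposition~\ref{loop} is only used at one scale at a time. Fix $\lambda\in\mathbb R$ and put
\[
X_r=-\frac\lambda{\pi\sqrt{V_n}}\sum_j\alpha_j\Im L(E_j+ir),\qquad \varphi(r)=\E[e^{iX_r}\mid\cS].
\]

We first consider the two ends of the range. For real $u$ and $r>0$,
\[
\pi\one_{u\le0}+\Im\log(u-ir)+\frac{ru}{u^2+r^2}\ll\frac{r^2}{u^2+r^2}.
\]
Take $r=1/n$, sum over $u=\lambda_j-E$, and do the same for the density $n\rho$. This gives
\[
\pi N_n(E)+\Im L(E+i/n)\ll1+|Y(E+i/n)|/n,
\]
which is bounded in $L^1$ by Proposition~\ref{L1}. It therefore suffices to prove that $\varphi(1/n)\to e^{-\lambda^2/2}$.

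For $|w|>D$,
\[
L(w)=-\sum_{p\ge1}\frac1{pw^p}\Big(\tr A^p-n\int x^p\rho(x)\,dx\Big).
\]
The numbers $(A^p)_{vv}$ and $\int x^p\rho$ lie in $[0,D^p]$, and they agree if the ball of radius $p$ around $v$ is a tree. Exposing this ball one edge at a time shows that it fails to be a tree with probability $\cO(D^{2p}/n)$. So $\E|L(E+i\eta_0)|\ll1$ if $\eta_0\ge2D^3$, and $\varphi(\eta_0)\to1$.

Between the two ends, we have
\[
\partial_rX_r=\frac\lambda{\pi\sqrt{V_n}}\sum_j\alpha_j\Re Y(E_j+ir).
\]
Apply Proposition~\ref{loop} with $w_l=E_l+ir$ and $\gamma_l=i\lambda\alpha_l/(2\pi\sqrt{V_n})$. It gives
\[
\varphi'(r)=\beta(r)\varphi(r)+\cO\Big(\frac{(r+1/(nr))^c}{r\sqrt{V_n}}\Big),
\]
where
\[
\beta(r)=\frac{\lambda^2}{\pi^2V_n}\sum_{j,l}\alpha_j\alpha_l\frac{2r}{(E_j-E_l)^2+4r^2}.
\]
The Poisson kernel is positive definite, so $\beta\ge0$. The error term has integral $\cO(V_n^{-1/2})$ over $[1/n,\eta_0]$. Finally,
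\[
\int_{1/n}^{\eta_0}\frac{2r\,dr}{(E_j-E_l)^2+4r^2}=\frac12\log\frac1{|E_j-E_l|+1/n}+\cO(1),
\]
so $\int_{1/n}^{\eta_0}\beta=\lambda^2/2+o(1)$. Solving the differential equation, we obtain
\[
\varphi(1/n)=\varphi(\eta_0)\exp\Big(-\int_{1/n}^{\eta_0}\beta\Big)+\cO(V_n^{-1/2})\longrightarrow e^{-\lambda^2/2}. \qed
\]

\section{Proof of Theorem~\ref{main} (iii) and related statements}

Fix $u\in\mathbb R$ and let $E=x_j+u\sqrt{\log n}/(\pi n\rho(x_j))$. Since $\rho$ is smooth and positive near $I$,
\[
n\int_{-\infty}^E\rho=j+\frac u\pi\sqrt{\log n}+o(1).
\]
Thus $\lambda_j\le E$ if and only if $N_n(E)\ge-\frac u\pi\sqrt{\log n}+o(1)$. Part (ii), with one energy and a slightly larger interval, has $V_n=\pi^{-2}\log n$. So the probability of this event tends to $\P(\mathcal N(0,1)\le u)$. \qed

\begin{example}
Part (ii) contains the following statements.
\begin{itemize}
\item If $[E,E+\delta_n]\subset I$ and $n\delta_n\to\infty$, then
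\[
\frac{\#\{j:E<\lambda_j\le E+\delta_n\}-n\int_E^{E+\delta_n}\rho}{\sqrt{2\pi^{-2}\log(n\delta_n)}}\overset{d}{\longrightarrow}\mathcal N(0,1).
\]
This is the analogue of the theorems of \cite{CL,Wie,Bah}, on macroscopic and mesoscopic intervals alike.
\item Suppose that $|E_j-E_l|+1/n=n^{-b_{jl}+o(1)}$ for all $j,l$. Then the vector $(\pi N_n(E_j)/\sqrt{\log n})_j$ converges in law to a centered Gaussian vector with covariance $(b_{jl})$. This follows from the Cram\'er--Wold device. A degenerate direction is handled by adding to it a small multiple of $N_n(E_1)$.
\end{itemize}
\end{example}

\subsubsection*{On the assumptions}
\begin{itemize}
\item The condition $D\ge3$ is used in Lemma~\ref{atom} and in the contraction factor $3/(2q)<1$ of Propositions~\ref{local} and~\ref{fourth}. For one permutation, $q=1$ and there is no contraction. This is consistent with the Poissonian limits of \cite{BN}.
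\item The condition $\delta_n\to0$ is needed in (i), since the macroscopic limits in \cite{DJPP,Joh} are not Gaussian for fixed degree.
\item We do not treat the spectral edges, where $\Im m$ and $1-qm^2$ degenerate. Nor do we treat bounded $n\delta_n$, for which the entries of $T$ are no longer small.
\end{itemize}

\end{document}
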